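# The fundamental lemma and smooth transfer for Bessel and Fourier–Jacobi periods. From isotropic vectors to arbitrary corank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu attached a pair of relative trace formulas to each Bessel or Fourier–Jacobi period on a product of unitary groups $U_n\times U_m$. He conjectured that their orbital integrals satisfy a fundamental lemma and admit smooth transfer. We prove both statements in every corank: smooth transfer over all $p$-adic fields, and the fundamental lemma for all odd $p$. The proof unfolds orbital integrals of corank zero, taken at isotropic vectors, into orbital integrals of higher corank.

## 1. Introduction

### 1.1. Linear and unitary types

**1.1.1.** Jacquet and Rallis [JR] proposed to study periods on $U_n\times U_{n-1}$ by comparing two relative trace formulas. Liu [Liu] extended the proposal to all Bessel and Fourier–Jacobi periods on $U_n\times U_m$. He formulated the two local conjectures on which the comparison rests: a fundamental lemma and the existence of smooth transfer.

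The global Gan–Gross–Prasad conjectures for these periods have since been proved by another route. Beuzart-Plessis and Chaudouard [BPC] deduce the Bessel case from periods of Eisenstein series in corank one. Boisseau, Lu and Xue [BLX] deduce the Fourier–Jacobi case from corank zero. This route leaves Liu's local conjectures open. We prove them by carrying the unfolding argument of [BPC] over to orbital integrals. We begin with a notation that treats both sides of the comparison at once.

**1.1.2. Notations.** Let $F$ be a finite extension of $\mathbb Q_p$. Let $E/F$ be a quadratic field extension, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. We fix a character $\mu$ of $E^\times$ extending $\eta$, an element $\tau\ne0$ with $\bar\tau=-\tau$, and a non-trivial character $\psi$ of $F$. We write $E^k$ for columns, $E_k$ for rows, $g^\dagger={}^t\bar g$, and $\mathcal S(Z)=C_c^\infty(Z)$.

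The *unramified situation* is the one where $p$ is odd, $E/F$ and $\mu$ are unramified, $\tau$ is a unit, and $\psi$ has conductor $\mathcal O_F$.

**1.1.3. Types.** A *type* of rank $k\ge 0$ is either the linear type or an invertible Hermitian $k\times k$ matrix $J$. It determines the following objects.

| | linear type | type $J$ |
|---|---|---|
| $G_k$ | $\mathrm{GL}_k(F)$ | $U(J)$ |
| $\widetilde G_k$ | $\{(g,\bar g):g\in \mathrm{GL}_k(E)\}$ | $U(J)\times U(J)$ |
| $X_k$ | $S_k=\{s\in \mathrm{GL}_k(E):s\bar s=1\}$ | $U(J)$ |
| $\mathcal V_k\subset E^k\times E_k$ | $F^k\times F_k$ | $\{(x,x^\dagger J)\}$ |
| $\chi:G_k\to\{\pm1\}$ | $\eta\circ\det$ | $1$ |

The group $\widetilde G_k$ acts on $X_k$ by $(g_1,g_2)\cdot\gamma=g_1\gamma g_2^{-1}$, and it contains $G_k$ diagonally. For $\mathbf x=(x,x^*)$ and $\mathbf v=(v,v^*)$ in $\mathcal V_k$, set $\langle\mathbf x,\mathbf v\rangle=x^*v+v^*x\in F$.

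Let $\mathcal H_k$ be a set of representatives for the classes of Hermitian matrices of rank $k$. We choose representatives as convenient.

In the unramified situation, a type is *good* if it is linear or if $J\in\mathrm{GL}_k(\mathcal O_E)$. The class that has a self-dual lattice is represented by a good $J$. The symbol $\mathbb 1$ denotes the characteristic function of the integral points for a good type, and the zero function for the other class. Haar measures are arbitrary, except that for good types the integral points have volume $1$.

**1.1.4. Corank zero.** Put $Y_k=X_k\times\mathcal V_k$. The group $\mathrm{GL}_k(E)$ acts on triples $y=(h,x,x^*)$ by $g\cdot y=(ghg^{-1},gx,x^*g^{-1})$. Set
$$\Delta(y)=\det(x,hx,\dots,h^{k-1}x),\qquad \omega(y)=\mu(\Delta(y))\,\mu(\det h)^{-\lfloor k/2\rfloor}.$$
We call $y$ *regular* if $x$ and $x^*$ are both cyclic for $h$. In that case its $G_k$-orbit is closed and its stabilizer is trivial. For $\Psi\in\mathcal S(Y_k)$ we put
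$$\mathrm{Orb}(y,\Psi)=\int_{G_k}\Psi(g^{-1}\cdot y)\chi(g)\,dg .$$
Regular elements $y'$ of linear type and $y$ of type $J$ *match* if they are conjugate under $\mathrm{GL}_k(E)$. A function $\Psi'$ of linear type *matches* a family $(\Psi_J)_{J\in\mathcal H_k}$ if $\omega(y')\mathrm{Orb}(y',\Psi')=\mathrm{Orb}(y,\Psi_J)$ for all matching $y'$ and $y$.

**1.1.5. Adding a hyperbolic plane.** A type of rank $k$ extends to a type of rank $k+2$. The linear type remains linear, and $J$ becomes $J^+$, where
$$J^+=\begin{pmatrix}&&1\\&J&\\1&&\end{pmatrix},\qquad M(x,x^*,z)=\begin{pmatrix}0&x^*&z\\&0&x\\&&0\end{pmatrix},\qquad w(t,h)=\begin{pmatrix}&&\bar t^{-1}\\&h&\\t&&\end{pmatrix}.$$
If $t\in E^\times$ and $h\in X_k$, then $w(t,h)\in X_{k+2}$. Let $\mathbf N^+$ be the group of all $\exp M(x,x^*,z)$ with entries in $E$. Set
$$N^+=\mathbf N^+\cap G_{k+2},\qquad \widetilde N^+=(\mathbf N^+\times\mathbf N^+)\cap\widetilde G_{k+2}.$$
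Let $e$ be the first basis vector and $e^*$ the last coordinate. Then $\mathbf e=(e,e^*)\in\mathcal V_{k+2}$ is isotropic, and its stabilizer in $G_{k+2}$ is $N^+\rtimes G_k$.

For $\mathbf x\in\mathcal V_k$ and $z\in F$, set
$$u(\mathbf x,z)=\exp\big(\tfrac\tau2M(x,x^*,z)\big),\qquad \tilde u(\mathbf x,z)=(u(\mathbf x,z),u(\mathbf x,z)^{-1}).$$
For every type, $\tilde u(\mathbf x,z)$ belongs to $\widetilde N^+$.

For $\mathbf v\in\mathcal V_k$, let $\lambda_{\mathbf v}(\exp M(x,x^*,z))=x^*v+v^*x$. We define a character of $\widetilde N^+$ by
$$\theta_{\mathbf v}(b_1,b_2)=\psi\big(\tau^{-1}(\lambda_{\mathbf v}(b_1)-\lambda_{\mathbf v}(b_2))\big).$$
It is trivial on $N^+$, and $\theta_{\mathbf v}(\tilde u(\mathbf x,z))=\psi(\langle\mathbf x,\mathbf v\rangle)$.

### 1.2. Liu's conjectures

**1.2.1. Groups.** Fix $m\ge0$ and $r\ge1$. Put $k=m+1$ in the *Bessel case* and $k=m$ in the *Fourier–Jacobi case*, and put $n=k+2r$.

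We start from the linear type of rank $k$, or from $W\in\mathcal H_m$. In the latter case the type of rank $k$ is $\mathrm{diag}(W,1)$ in the Bessel case and $W$ in the Fourier–Jacobi case. Adding $r$ planes gives a type of rank $n$, denoted by $V_W$ on the unitary side. We write $G=G_n$ and $X=X_n$.

For $1\le i\le r$, let $\mathbf e_i,N_i,\widetilde N_i,u_i,\tilde u_i$ be the objects of §1.1.5 for the passage from rank $n-2i$ to rank $n-2i+2$. Set
$$N=N_1\cdots N_r,\qquad \widetilde N=\widetilde N_1\cdots\widetilde N_r,\qquad B=N\rtimes G_m .$$

**1.2.2. The case of Bessel periods.** Let $\mathbf e_{r+1}\in\mathcal V_k$ be the pair formed by the last basis vector and the last coordinate. Its stabilizer in $G_k$ is $G_m$. We set
$$H=\widetilde N,\qquad \theta(\nu_1\cdots\nu_r)=\prod_{i=1}^r\theta_{\mathbf e_{i+1}}(\nu_i)\quad(\nu_i\in\widetilde N_i).$$
A *parameter* is a pair $(\mathbf t,y)$ with $\mathbf t\in(E^\times)^r$ and $y=(h,\mathbf e_{r+1})\in Y_k$ regular. We attach to it the point
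$$\gamma(\mathbf t,y)=w(t_1,w(t_2,\dots,w(t_r,h)\dots))\in X.$$

**1.2.3. The case of Fourier–Jacobi periods.** We set
$$H=\widetilde N_1\cdots\widetilde N_{r-1}N_r\,\tilde u_r(0,F),\qquad \theta(\nu_1\cdots\nu_{r-1}b\,\tilde u_r(0,z))=\psi(z)\prod_{i=1}^{r-1}\theta_{\mathbf e_{i+1}}(\nu_i).$$
The group $H$ is normal in $\widetilde N$, and $\mathbf x\mapsto\tilde u_r(\mathbf x,0)$ identifies $\mathcal V_m$ with $\widetilde N/H$. A *parameter* is a pair $(\mathbf t,y)$ with $\mathbf t\in(E^\times)^r$ and $y=(h,\mathbf x)\in Y_k$ regular. We attach to it the point
$$\gamma(\mathbf t,y)=\tilde u_r(\mathbf x,0)\cdot w(t_1,\dots,w(t_r,h)\dots).$$

**1.2.4. Orbital integrals.** In both cases $H$ contains $N$, the character $\theta$ is trivial on $N$, and $B$ normalizes the pair $(H,\theta)$. For $f\in\mathcal S(X)$ and $g\in G$, write $f^g(\gamma)=f(g^{-1}\gamma g)$. We define
$$\mathrm{Kl}(\mathbf t,y;f)=\int_Hf(\nu\cdot\gamma(\mathbf t,y))\theta(\nu)\,d\nu,\qquad O(\mathbf t,y;f)=\int_{G_m}\mathrm{Kl}(\mathbf t,y;f^g)\chi(g)\,dg.$$
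These integrals converge by Lemma 2.3.2.1.

Up to the choice of coordinates, they are the regular orbital integrals of [Liu], after the usual reduction of test functions to $S_n$ and to $U(V_W)$. In the Fourier–Jacobi case Liu's test functions also involve a Weil representation. We show in §2.4 that it can be absorbed into $f$.

Parameters $(\mathbf t,y')$ of linear type and $(\mathbf t,y)$ of type $W$ *match* if $y'$ and $y$ do. Put $\varepsilon=1$ if $n$ is even and $\varepsilon=0$ if $n$ is odd. The transfer factor is
$$\Omega(\mathbf t,y')=\mu(t_1\cdots t_r)^{-\varepsilon}\,\omega(y').$$
A function $f'\in\mathcal S(S_n)$ and a family $f_W\in\mathcal S(U(V_W))$, $W\in\mathcal H_m$, are *transfers* of each other if, for all matching parameters,
$$\Omega(\mathbf t,y')\,O(\mathbf t,y';f')=O(\mathbf t,y;f_W).$$

**1.2.5. Main results.** Both theorems hold for all $m\geq 0$ and $r\ge1$, in the Bessel case and in the Fourier–Jacobi case.

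**Theorem 1.2.5.1 (fundamental lemma).** *In the unramified situation, let $(\mathbf t,y')$ match a parameter $(\mathbf t,y)$ of type $W$. Then*
$$(-1)^{\mathrm{val}\,\Delta(y')+\varepsilon\,\mathrm{val}(t_1\cdots t_r)}\;O(\mathbf t,y';\mathbb 1_{S_n(\mathcal O_F)})=\begin{cases}O(\mathbf t,y;\mathbb 1_{U(V_W)(\mathcal O_F)})&\text{if $W$ is good,}\\0&\text{otherwise.}\end{cases}$$

**Theorem 1.2.5.2 (smooth transfer).** *Let $E/F$ be any quadratic extension of $p$-adic fields. Every $f'\in\mathcal S(S_n)$ has a transfer $(f_W)$. Every family $(f_W)$ has a transfer $f'$.*

**Remarks 1.2.5.3.**

1. The excluded value $r=0$ is known, and it is our input. In corank one, the fundamental lemma is due to Yun and Gordon [Yun], Beuzart-Plessis [BP] and Zhang [Z2], and smooth transfer is due to Zhang [Z1]. Corank zero is treated by Liu [Liu] and Xue [Xue].
2. For $r\ge1$, Liu proved the vanishing part of Theorem 1.2.5.1. For $m=0$ the comparison is the one proposed by Flicker [Fl], and the fundamental lemma for $(n,m)=(3,0)$ is due to Jacquet [J1]. Zhang [Z3] took up the Bessel conjecture and formulated an arithmetic analogue. We know of no earlier proof of either theorem in general corank.
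3. We do not treat archimedean fields. We also do not treat the fundamental lemma for $p=2$, or for other elements of the Hecke algebra.

### 1.3. On the unfolding of orbital integrals

**1.3.1.** The argument of [BPC, §§8.5–8.6] has two parts. First, the period of an Eisenstein series unfolds to an integral of translates of the Bessel period. Second, no information is lost, because Fourier transforms along a unipotent radical localize this integral. We follow the same plan, with the isotropic vector $\mathbf e_1$ in place of the Eisenstein series.

For $\Psi\in\mathcal S(Y_n)$ and $g\in G$, put $\Psi^g(\gamma)=\Psi(g^{-1}\cdot(\gamma,\mathbf e_1))$. The unfolded integral is
$$I(\mathbf t,y;\Psi)=\int_{B\backslash G}O(\mathbf t,y;\Psi^g)\chi(g)\,dg. \tag{1}$$
We show that it is an orbital integral of corank zero in rank $k$. The test function is obtained from $\Psi$ by $r$ operations, each of which preserves matching. We then show that the functions $I(\cdot\,;\Psi)$ are exactly the functions $O(\cdot\,;f)$.

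Induction on the rank through Fourier transforms goes back to Jacquet's work on Kloosterman integrals [J2]. It also drives the proof in [BP], where the rank drops by one along a vector of unit norm. Here it drops by two along an isotropic vector.

### 1.4. Organization of the paper

**1.4.1.** Section 2 states the known results that we use and fixes coordinates. Section 3 constructs the operations that lower the rank. Section 4 studies the integral (1). The theorems are proved in Section 5.

## 2. Preliminaries

We write $a\doteq b$ if $a=cb$, where $c\in\mathbb C^\times$ depends only on the type and on our fixed choices, and $c=1$ for good types in the unramified situation. In §§2.1, 2.2, 2.3.1 and Section 3, the rank $k\geq0$ is arbitrary.

### 2.1. The Jacquet–Rallis comparison

**2.1.1.** Let $\mathfrak X_k$ be $M_k(F)$ for the linear type, and $\{h\in M_k(E):h^\dagger J=Jh\}$ for the type $J$. Regularity, orbital integrals and matching on $\mathfrak X_k\times\mathcal V_k$ are defined as in §1.1.4, with transfer factor $\eta(\Delta(y))$. On this space and on $Y_k$, we use the partial Fourier transform
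$$\widehat\Psi(h,\mathbf v)=\int_{\mathcal V_k}\Psi(h,\mathbf x)\psi(\langle\mathbf x,\mathbf v\rangle)\,d\mathbf x.$$

**Theorem 2.1.1.1.** *The following statements hold on $\mathfrak X_k\times\mathcal V_k$.*

1. (Zhang [Z1, §§3–4].) *Every $\Psi'$ matches some family $(\Psi_J)$, and every family is matched by some $\Psi'$.*
2. (Zhang [Z1, Theorem 4.17].) *There are constants $c_J\in\mathbb C^\times$ such that, whenever $\Psi'$ matches $(\Psi_J)$, the function $\widehat{\Psi'}$ matches $(c_J\widehat{\Psi_J})$.*
3. (Beuzart-Plessis [BP], after [Yun]; see also [Z2].) *In the unramified situation, $\mathbb 1$ matches the family $(\mathbb 1)$.*

### 2.2. Passage to the group

**2.2.1.** The following consequence is essentially known (see [Liu], [Xue]). We include a proof because we need it with our transfer factor and for residue fields of any size.

**Proposition 2.2.1.1.** *The three statements of Theorem 2.1.1.1 hold on $Y_k$. In the unramified situation, $c_J=1$ for good $J$.*

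*Proof.* Let $\xi\in E$ have norm $1$. The Cayley map $h\mapsto\tau(\xi+h)(\xi-h)^{-1}$ is a homeomorphism
$$\{h\in X_k:\det(\xi-h)\neq0\}\longrightarrow\{h\in\mathfrak X_k:\det(h+\tau)\ne0\}.$$
It commutes with conjugation, and it preserves regularity and matching. The polynomials $(\xi+T)^j(\xi-T)^{k-1-j}$, for $0\le j<k$, form a basis of the polynomials of degree $<k$. So the Cayley map multiplies $\Delta$ by a constant times $\det(\xi-h)^{1-k}$. The ratio of the two transfer factors is therefore a locally constant function of the characteristic polynomial of $h$.

Multiplication by such functions preserves matching and commutes with the partial Fourier transform. A compact set of characteristic polynomials is covered by finitely many disjoint compact open sets, each lying in one Cayley chart. Cutting the test functions along these sets reduces statements 1 and 2 to Theorem 2.1.1.1. In statement 1, we cut the resulting transfer along the same set, so that it stays in the chart.

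For statement 3 we count lattices, as in [Yun]. Let $y'=(s,x,x^*)$ match $y$, and let $P$ be their common characteristic polynomial. If $P\notin\mathcal O_E[T]$, both sides vanish. Otherwise $\mathcal O_E[T]/(P)$ carries the semilinear involution $T\mapsto T^{-1}$. Its fixed ring $R$ satisfies $R\otimes\mathcal O_E=\mathcal O_E[T]/(P)$. The ring $R$ acts on $F^k$ on the linear side, and by self-adjoint operators on the unitary side.

We have
$$\omega(y')\mathrm{Orb}(y',\mathbb 1)=\sum_L(-1)^{\mathrm{length}(L/Rx)},$$
where $L\subset F^k$ runs over the $R$-stable lattices with $x\in L$ and $x^*L\subset\mathcal O_F$. Similarly, $\mathrm{Orb}(y,\mathbb 1)$ is the number of $R$-stable self-dual lattices containing the vector of $y$. The same descriptions hold on $\mathfrak X_k\times\mathcal V_k$, with $R=\mathcal O_F[h]$. So the two numbers agree whenever $R$ is generated by one element.

Both numbers are multiplicative over the local factors $R_i$ of $R$. Let $\varpi$ be a uniformizer. After an unramified base change, $R_i/\varpi$ is a quotient of a polynomial ring in one variable over a field. Its maximal ideal is therefore principal. A finite local algebra over a finite field with principal maximal ideal is generated by one element. By Nakayama's lemma, so is $R_i$. This proves statement 3.

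Finally, $\widehat{\mathbb 1}=\mathbb 1$, and for good $J$ the orbital integrals of $\mathbb 1$ are not all zero. Hence $c_J=1$. ∎

### 2.3. Coordinates on the big cell

**2.3.1.** For $t\in E^\times$, let $X_{k+2}^t$ be the closed subset of $X_{k+2}$ defined by $e^*\gamma e=t$.

**Lemma 2.3.1.1.**

1. *The map $(\nu,h)\mapsto\nu\cdot w(t,h)$ is a homeomorphism $\widetilde N^+\times X_k\to X^t_{k+2}$.*
2. *The map $(b,\mathbf x,z)\mapsto b\,\tilde u(\mathbf x,z)$ is a homeomorphism $N^+\times\mathcal V_k\times F\to\widetilde N^+$, and $d\nu\doteq db\,d\mathbf x\,dz$.*

*Proof.* 1. Let $\gamma\in\mathrm{GL}_{k+2}(E)$ have lower left entry $t$. By Gaussian elimination, $\gamma=b_1wb_2^{-1}$ uniquely, where $b_1,b_2\in\mathbf N^+$ and $w$ is block antidiagonal with blocks $t',h,t$. The factors depend continuously on $\gamma$.

The space $X_{k+2}$ is the fixed locus of $\gamma\mapsto\bar\gamma^{-1}$, or of $\gamma\mapsto (J^+)^{-1}(\gamma^\dagger)^{-1}J^+$. These involutions preserve $\mathbf N^+$ and the set of block antidiagonal matrices. By uniqueness, $\gamma\in X_{k+2}$ if and only if $(b_1,b_2)\in\widetilde N^+$, $h\in X_k$ and $t'=\bar t^{-1}$.

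2. Let $(b_1,b_2)\in\widetilde N^+$. Then $b_2^{-1}b_1=u(\mathbf x,z)^2$ for a unique $(\mathbf x,z)$. The element $b=b_1u(\mathbf x,z)^{-1}=b_2u(\mathbf x,z)$ lies in $N^+$. This gives the inverse map.

In exponential coordinates the map is linear, except for a central term that depends only on the non-central coordinates. Its Jacobian is therefore constant. For good types it is a bijection on integral points. ∎

**2.3.2.** We return to the setting of §1.2.

**Lemma 2.3.2.1.** *For each parameter, the map $G_m\times H\to X$ given by $(g,\nu)\mapsto g^{-1}(\nu\cdot\gamma(\mathbf t,y))g$ is proper.*

*Proof.* By repeated use of Lemma 2.3.1.1, the map $(\nu,h)\mapsto\nu\cdot w(t_1,\dots,w(t_r,h)\dots)$ is a closed embedding of $\widetilde N\times X_k$ in $X$. Our map equals $(g^{-1}\nu g)\cdot\gamma(\mathbf t,g^{-1}\cdot y)$. Its $X_k$-coordinate is $g^{-1}hg$. In the Fourier–Jacobi case, the class of its $\widetilde N$-coordinate in $\widetilde N/H$ is $g^{-1}\cdot\mathbf x$.

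So if the value stays in a compact set, then so does $g^{-1}\cdot y$. Since $y$ is regular, $g$ stays in a compact set, and then so does $\nu$. ∎

### 2.4. The Weil representation

**2.4.1.** Consider the Fourier–Jacobi case. For $\phi\in\mathcal S(\mathcal V_m)$, define a function on the set of all $u_r(\mathbf x,z)^2$ by
$$\tilde\phi(u_r(\mathbf x,z)^2)=\psi(z)\phi(\mathbf x).$$
The group $\widetilde N$ acts on this set through its quotient $\widetilde N_r$, by $(b_1,b_2)\cdot j=b_1jb_2^{-1}$.

This makes $\mathcal S(\mathcal V_m)$ a representation of $\widetilde N_r$. For the linear type it is the Schrödinger representation. For a unitary type it is the tensor product of the Schrödinger representation of $N_r$ with its dual.

Put $\zeta=w(t_1,\dots,w(t_r,h)\dots)$ and $\theta^-=\prod_{i<r}\theta_{\mathbf e_{i+1}}$. In this model, the Fourier–Jacobi orbital integral of $f\otimes\phi$ is
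$$\int_{G_m}\int_{\widetilde N}f^g(\nu\cdot\zeta)\,\tilde\phi\big(g^{-1}(\nu\cdot u_r(\mathbf x,0)^{-2})g\big)\,\theta^-(\nu)\chi(g)\,d\nu\,dg.$$
Substitute $\nu=\tilde u_r(g\cdot\mathbf x',0)\,\nu'\,\tilde u_r(\mathbf x,0)$, with $\mathbf x'\in\mathcal V_m$ and $\nu'\in H$. The integral becomes $\doteq O(\mathbf t,y;f_\phi)$, where
$$f_\phi(\gamma)=\int_{\mathcal V_m}f(\tilde u_r(\mathbf x',0)\cdot\gamma)\,\phi(\mathbf x')\,d\mathbf x'.$$
We have $f=f_\phi$ when $\phi$ has integral $1$ and small enough support near $0$. In the unramified situation, $\mathbb 1\otimes\mathbb 1$ gives $\mathbb 1$. So our theorems are equivalent to their versions with test functions in $\mathcal S(X)\otimes\mathcal S(\mathcal V_m)$.

## 3. Descent along an isotropic vector

### 3.1. Regular orbits and transfer factors

**3.1.1.** In this section $\varepsilon=1$ if $k$ is even, and $\varepsilon=0$ if $k$ is odd. For $t\in E^\times$, $z\in F$ and $y=(h,\mathbf x)\in Y_k$, set
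$$y^+=\big(\tilde u(\mathbf x,z)\cdot w(t,h),\ \mathbf e\big)\in Y_{k+2}.$$

**Lemma 3.1.1.1.** *If $y$ is regular, then $y^+$ is regular and*
$$\omega(y^+)=\mu(-\tau)^k\,\eta(-1)^{\lfloor k/2\rfloor+1}\,\mu(t)^{-\varepsilon}\,\omega(y).$$
*If $y'$ matches $y$, then $y'^+$ matches $y^+$.*

*Proof.* Write $u=u(\mathbf x,z)$ and $w=w(t,h)$. The element $u$ fixes $\mathbf e$ and has determinant $1$. To compute $\Delta$, we may therefore replace $uwu$ by $\gamma=wu^2$.

Let $e'$ be the last basis vector, let $v$ lie in the middle block $E^k$, and let $z'$ be the upper right entry of $u^2$. Then
$$\gamma e=te',\qquad \gamma e'=\tau hx+z'te'+\bar t^{-1}e,\qquad\gamma v=hv+t\tau(x^*v)e'.$$
By induction on $j\geq1$, the vector $\gamma^{j+1}e$ is congruent to $t\tau h^jx$ modulo the span of $e,e',hx,\dots,h^{j-1}x$. Hence
$$\Delta(y^+)=(-\tau)^k\,t^{k+1}\det(h)\,\Delta(y).$$

Now apply transposition, followed by the exchange of $e$ and $e'$. This swaps the roles of vectors and covectors, and preserves the shape of $u$ and $w$. The same computation shows that $e^*$ is cyclic when $x^*$ is. So $y^+$ is regular.

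We have $\det w=-t\bar t^{-1}\det h$ and $\mu(t\bar t^{-1})=\mu(t)^2$. The formula for $\omega$ follows, because $k+1-2(\lfloor k/2\rfloor+1)=-\varepsilon$.

Finally, if $g\in\mathrm{GL}_k(E)$ carries $y'$ to $y$, then $\mathrm{diag}(1,g,1)$ carries $y'^+$ to $y^+$. ∎

### 3.2. Descent of test functions

**3.2.1.** Let $A^+$ be the group of matrices $a=\mathrm{diag}(a_1,1_k,a_1')$ in $G_{k+2}$. Let $\delta(a)$ be the modulus of $a$ acting on $N^+$. Choose a maximal compact subgroup $K$ with $G_{k+2}=N^+G_kA^+K$; for good types, take the integral points. The Iwasawa formula reads
$$dg\doteq db\,dg'\,\delta(a)^{-1}da\,d\kappa\qquad(g=bg'a\kappa).$$

For $\Psi\in\mathcal S(Y_{k+2})$, write $\Psi^g(\gamma)=\Psi(g^{-1}\cdot(\gamma,\mathbf e))$. For $\gamma\in X^t_{k+2}$, put
$$\Psi_t(\gamma)=\int_{A^+}\int_K\Psi^{a\kappa}(\gamma)\chi(a\kappa)\delta(a)^{-1}d\kappa\,da.$$
On the support of the integrand, the pair $a^{-1}\cdot\mathbf e=(a_1^{-1}e,a_1'e^*)$ is bounded. So is the lower left entry $ta_1/a_1'$ of $a^{-1}\gamma a$. Thus $a$ stays in a compact set that depends only on $t$ and $\Psi$. It follows that $\Psi_t\in\mathcal S(X^t_{k+2})$.

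By Lemma 2.3.1.1, the function
$$D_t\Psi(h,\mathbf x,z)=\int_{N^+}\Psi_t\big(b\,\tilde u(\mathbf x,z)\cdot w(t,h)\big)\,db$$
belongs to $\mathcal S(Y_k\times F)$. We define two elements of $\mathcal S(Y_k)$:
$$R_t\Psi(h,\mathbf v)=\int_{\mathcal V_k}\int_FD_t\Psi(h,\mathbf x,z)\psi(\langle\mathbf x,\mathbf v\rangle)\,dz\,d\mathbf x,$$
$$Q_t\Psi(h,\mathbf x)=\int_FD_t\Psi(h,\mathbf x,z)\psi(z)\,dz .$$
By the same lemma,
$$R_t\Psi(h,\mathbf v)\doteq\int_{\widetilde N^+}\Psi_t(\nu\cdot w(t,h))\,\theta_{\mathbf v}(\nu)\,d\nu. \tag{2}$$

**3.2.2.** These operations preserve matching.

**Proposition 3.2.2.1.** *Let $T_t$ be $R_t$ or $Q_t$. There are constants $d_J\in\mathbb C^\times$, for $J\in\mathcal H_k$, with the following property. If $\Psi'$ matches $(\Psi_{J})_{J\in\mathcal H_{k+2}}$ and $t\in E^\times$, then $\mu(t)^{-\varepsilon}T_t\Psi'$ matches $(d_J\,T_t\Psi_{J^+})_{J\in\mathcal H_k}$. In the unramified situation, $d_J=1$ for good $J$.*

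*Proof.* The group $G_k$ fixes $\mathbf e$ and preserves the Haar measure of $N^+$. For $g'\in G_k$ we have
$$g'^{-1}\big(\tilde u(\mathbf x,z)\cdot w(t,h)\big)g'=\tilde u(g'^{-1}\cdot\mathbf x,z)\cdot w(t,g'^{-1}hg').$$
Let $y$ be regular. Then $y^+$ is regular, so its orbital integral converges absolutely. The Iwasawa formula gives, for every type,
$$\mathrm{Orb}(y^+,\Psi)\doteq\mathrm{Orb}\big(y,D_t\Psi(\cdot,z)\big).$$

Combine this with Lemma 3.1.1.1. For each $z$, the function $\mu(t)^{-\varepsilon}D_t\Psi'(\cdot,z)$ matches $(d_JD_t\Psi_{J^+}(\cdot,z))$. The constants $d_J$ do not depend on $t$, on $z$ or on the functions. They equal $1$ for good $J$ in the unramified situation.

The dependence on $z$ is locally constant and compactly supported. Integrating against $\psi(z)$ gives the statement for $Q_t$. Integrating against $1$ and applying statement 2 of Proposition 2.2.1.1 gives the statement for $R_t$. ∎

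## 4. The unfolded integral

We return to the setting of §1.2. Put $\ell=r+1$ in the Bessel case and $\ell=r$ in the Fourier–Jacobi case.

### 4.1. Support

**4.1.1.** Let $A\subset G$ be the group of matrices $a=\mathrm{diag}(a_1,\dots,a_r,1_k,a_r',\dots,a_1')$. Let $K$ be a maximal compact subgroup with $G=NAG_kK$; for good types, take the integral points.

**Lemma 4.1.1.1.** *Let $\Psi\in\mathcal S(Y_n)$. There is a compact set $C\subset G$ such that $\mathrm{Kl}(\mathbf t,y;\Psi^g)=0$ for all parameters and all $g\notin BC$. For a good type in the unramified situation and $\Psi=\mathbb 1$, one can take $C=K$.*

*Proof.* Choose a compact open subgroup $\widetilde K\subset\widetilde G_n$, normalized by $K$, that fixes $\Psi$ when acting on the first variable. Then $g\widetilde Kg^{-1}$ fixes $\Psi^g$.

Suppose that $\mathrm{Kl}(\mathbf t,y;\Psi^g)\ne0$. Then $\theta$ is trivial on $H\cap g\widetilde Kg^{-1}$. Write $g=bd\kappa$, with $b\in N$, $\kappa\in K$ and $d=ag_0\in AG_k$. Since $N$ normalizes $(H,\theta)$, the character $\theta$ is trivial on $H\cap d\widetilde Kd^{-1}$. All the bounds below depend only on $\Psi$.

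Let $1\le i<\ell$. Let $d_i$ be the central block of $d$ of size $n-2i$, and write $\mathbf e_{i+1}=(e_{i+1},e_{i+1}^*)$. Then
$$\theta\big(d\,\tilde u_i(\mathbf x,0)\,d^{-1}\big)=\psi(\langle\mathbf x,\mathbf v_i\rangle),\qquad \mathbf v_i=\big(a_id_i^{-1}e_{i+1},\ a_i'^{-1}e_{i+1}^*d_i\big).$$
This equals $1$ for all $\mathbf x$ in a fixed lattice, so $\mathbf v_i$ is bounded. For $i<r$, this bounds $a_i/a_{i+1}$ and $a'_{i+1}/a'_i$.

The quotient $a_r/a_r'$ is also bounded. In the Bessel case, it is the product of the two components of $\mathbf v_r$. In the Fourier–Jacobi case, we use
$$\theta\big(d\,\tilde u_r(0,z)\,d^{-1}\big)=\psi(za_r/a_r').$$
Finally, $\Psi^g\neq0$ forces $g^{-1}\cdot\mathbf e_1$ to be bounded. This bounds $a_1^{-1}$ and $a_1'$. Altogether,
$$1\ll|a_1|\ll\dots\ll|a_r|\ll|a_r'|\ll\dots\ll|a_1'|\ll1. \tag{3}$$
So $a$ stays in a compact set. This settles the Fourier–Jacobi case, where $G_k=G_m$.

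In the Bessel case, the bound on $\mathbf v_r$ now shows that $g_0^{-1}\cdot\mathbf e_{r+1}$ is bounded. The orbit map identifies $G_m\backslash G_k$ with the closed set $\{v^*v=1\}\subset\mathcal V_k$. So $g_0$ stays in a compact set modulo $G_m$.

Now let $\Psi=\mathbb 1$, and take for $\widetilde K$ the integral points. The lattice of integral points in each $\mathcal V_j$ is self-dual. So every "bounded" above becomes "integral", and every $\ll$ in (3) becomes $\le$. Thus $a\in K$.

In the Bessel case, $g_0^{-1}\cdot\mathbf e_{r+1}$ is then an integral pair with $v^*v=1$. Such a pair splits off a rank one summand of the standard lattice. The complement is free, and it is self-dual in the unitary case. Hence $K\cap G_k$ is transitive on these pairs, and $g_0\in G_mK$. In both cases $g\in BK$. ∎

**4.1.2.** Fix a parameter. By Lemmas 4.1.1.1 and 2.3.2.1, the function $g\mapsto\mathrm{Kl}(\mathbf t,y;\Psi^g)$ belongs to $\mathcal S(N\backslash G)$. So (1) converges and, with quotient measures,
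$$I(\mathbf t,y;\Psi)=\int_{N\backslash G}\mathrm{Kl}(\mathbf t,y;\Psi^g)\chi(g)\,dg. \tag{4}$$

**Corollary 4.1.2.1.** *In the unramified situation, $I(\mathbf t,y;\mathbb 1)=O(\mathbf t,y;\mathbb 1)$.*

*Proof.* Both sides vanish for a type that is not good. For a good type, the integral (1) reduces to $B\backslash BK$, which has volume $1$. For $\kappa\in K$ we have $\mathbb 1^\kappa=\mathbb 1$ and $\chi(\kappa)=1$. ∎

### 4.2. Reduction to corank zero

**4.2.1.** Let $T_t=R_t$ in the Bessel case and $T_t=Q_t$ in the Fourier–Jacobi case.

**Proposition 4.2.1.1.** *For every $\Psi\in\mathcal S(Y_n)$ and every parameter,*
$$I(\mathbf t,y;\Psi)\doteq\mathrm{Orb}\big(y,\ T_{t_r}R_{t_{r-1}}\cdots R_{t_1}\Psi\big).$$

*Proof.* Write $N=N_1\rtimes N'$. In (4), put $g=g'a\kappa$, with $g'\in N'\backslash G_{n-2}$ and with $a,\kappa$ as in §3.2.1. The integrand has compact support, so we may integrate over $(a,\kappa)$ first. Since $g'$ fixes $\mathbf e_1$, we have $\Psi^{g'a\kappa}=(\Psi^{a\kappa})^{g'}$.

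Suppose first that $\ell\ge2$. Then $H=\widetilde N_1\rtimes H'$ and $\theta=\theta_{\mathbf e_2}\theta'$, where $(H',\theta')$ is the pair attached to $r-1$. Also $\gamma(\mathbf t,y)=w(t_1,\gamma')$, where $\gamma'=\gamma((t_2,\dots,t_r),y)$. If $r=1$, we take $H'=N'=1$ and $\gamma'=h$.

Conjugating the variable in $\widetilde N_1$ by $g'$ gives
$$\mathrm{Kl}(\mathbf t,y;\Psi^{g'a\kappa})\doteq\int_{H'}\int_{\widetilde N_1}\Psi^{a\kappa}\Big(\nu\cdot w\big(t_1,g'^{-1}(\nu'\cdot\gamma')g'\big)\Big)\theta_{g'^{-1}\cdot\mathbf e_2}(\nu)\,\theta'(\nu')\,d\nu\,d\nu'.$$
For fixed $g'$, the variables $a,\kappa,\nu,\nu'$ all range over compact sets. We integrate over $(a,\kappa)$ and use (2):
$$I(\mathbf t,y;\Psi)\doteq\int_{N'\backslash G_{n-2}}\int_{H'}R_{t_1}\Psi\big(g'^{-1}\cdot(\nu'\cdot\gamma',\mathbf e_2)\big)\,\theta'(\nu')\,d\nu'\,\chi(g')\,dg'.$$
If $r\ge2$, this is the integral (4) for $r-1$ and the function $R_{t_1}\Psi$, and we conclude by induction. If $r=1$, we are in the Bessel case, and this is $\mathrm{Orb}(y,R_{t_1}\Psi)$.

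There remains the Fourier–Jacobi case with $r=1$. Here $H=N_1\tilde u_1(0,F)$, so
$$\mathrm{Kl}(\mathbf t,y;\Psi^{g'a\kappa})\doteq\int_F\int_{N_1}\Psi^{a\kappa}\big(b\,\tilde u_1(g'^{-1}\cdot\mathbf x,z)\cdot w(t_1,g'^{-1}hg')\big)\psi(z)\,db\,dz.$$
Integrating over $(a,\kappa)$ gives $Q_{t_1}\Psi(g'^{-1}\cdot y)$. Integrating over $g'$ then gives $\mathrm{Orb}(y,Q_{t_1}\Psi)$. ∎

### 4.3. The space of unfolded integrals

**4.3.1.** The next statement is a geometric counterpart of the non-vanishing criterion in [BPC, §8.6]. Its second half uses the same kind of Fourier localization.

**Proposition 4.3.1.1.** *For each type, the following two spaces of functions of $(\mathbf t,y)$ coincide:*
$$\{I(\cdot\,;\Psi):\Psi\in\mathcal S(Y_n)\}=\{O(\cdot\,;f):f\in\mathcal S(X)\}.$$

*Proof.* Let $\Psi$ be given, and let $C$ be as in Lemma 4.1.1.1. Choose $\beta\in\mathcal S(G)$ with $\int_B\beta(bg)\,db=1$ for all $g\in BC$. Put
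$$f=\int_G\beta(g)\chi(g)\Psi^g\,dg\in\mathcal S(X).$$
The function $g\mapsto O(\mathbf t,y;\Psi^g)\chi(g)$ is left $B$-invariant and supported in $BC$. Hence $O(\cdot\,;f)=I(\cdot\,;\Psi)$. The essential point is that $C$ does not depend on the parameter.

For the converse, set $P_j=N_1\cdots N_j\rtimes G_{n-2j}$ for $0\le j\le r$. In the Bessel case, also set $P_{r+1}=B$. We obtain a chain of unimodular groups
$$G=P_0\supset P_1\supset\dots\supset P_\ell=B.$$
For $g\in P_j$ and $j<\ell$, let $\underline g$ be its image in $G_{n-2j}$. The map $g\mapsto\underline g^{-1}\cdot\mathbf e_{j+1}$ is a homeomorphism of $P_{j+1}\backslash P_j$ onto a locally closed subset of $\mathcal V_{n-2j}$.

We drop the parameter from the notation. For $1\le j\le\ell$ and $f\in\mathcal S(X)$, put
$$I_j(f)=\int_{N\backslash P_j}\mathrm{Kl}(f^g)\chi(g)\,dg.$$
The integrand has compact support, by §4.1.2 applied to $f\otimes\alpha$ with $\alpha(\mathbf e_1)=1$. We have $I_\ell=O$.

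For $0\le j<\ell$ and $\alpha\in\mathcal S(\mathcal V_{n-2j})$, consider
$$\int_{P_{j+1}\backslash P_j}\alpha(\underline g^{-1}\cdot\mathbf e_{j+1})\,I_{j+1}(f^g)\chi(g)\,dg. \tag{5}$$
We make two observations about (5).

First, (5) equals $I_{j+1}(f)$ for a suitable $\alpha$ that does not depend on the parameter. Indeed, choose a compact open subgroup $K_1\subset G_{n-2j}$ that fixes $f$ under conjugation and on which $\chi$ is trivial. Choose a compact open neighbourhood of $\mathbf e_{j+1}$ that meets the orbit only inside $K_1\cdot\mathbf e_{j+1}$. A suitable multiple of its characteristic function will do.

Second, if $j=0$, then (5) equals $I(f\otimes\alpha)$. If $j\geq1$, then (5) equals $I_j(f_1)$ for a function $f_1\in\mathcal S(X)$ that does not depend on the parameter. To see this, choose $\alpha^\vee\in\mathcal S(\mathcal V_{n-2j})$ with
$$\alpha(\mathbf v)=\int\alpha^\vee(\mathbf x)\psi(-\langle\mathbf x,\mathbf v\rangle)\,d\mathbf x,$$
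and set
$$f_1(\gamma)=\int f(\tilde u_j(\mathbf x,0)\cdot\gamma)\,\alpha^\vee(\mathbf x)\,d\mathbf x.$$
For $g\in P_j$, the element $g\,\tilde u_j(\mathbf x,0)\,g^{-1}$ lies in $H$. The value of $\theta$ on it is $\psi(\langle\mathbf x,\underline g^{-1}\cdot\mathbf e_{j+1}\rangle)$. Therefore
$$\mathrm{Kl}(f_1^g)=\alpha(\underline g^{-1}\cdot\mathbf e_{j+1})\,\mathrm{Kl}(f^g).$$
Integrating in stages shows that $I_j(f_1)$ is (5).

We now start from $O(f)=I_\ell(f)$ and apply both observations for $j=\ell-1,\dots,0$. This produces $\Psi$ with $I(\cdot\,;\Psi)=O(\cdot\,;f)$. ∎

## 5. Proof of the main theorems

### 5.1. Comparison of unfolded integrals

**5.1.1. Proposition 5.1.1.1.** *There are constants $C_W\in\mathbb C^\times$, for $W\in\mathcal H_m$, with the following property. If $\Psi'\in\mathcal S(Y_n)$ matches $(\Psi_J)_{J\in\mathcal H_n}$, then for all matching parameters*
$$\Omega(\mathbf t,y')\,I(\mathbf t,y';\Psi')=C_W\,I(\mathbf t,y;\Psi_{V_W}).$$
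*In the unramified situation, $C_W=1$ for good $W$.*

*Proof.* Apply Proposition 3.2.2.1 successively with $t_1,\dots,t_r$. All the ranks involved have the parity of $n$, so $\varepsilon$ is the same at each step. We find that
$$\mu(t_1\cdots t_r)^{-\varepsilon}\,T_{t_r}R_{t_{r-1}}\cdots R_{t_1}\Psi'$$
matches the corresponding family of rank $k$. This holds up to constants that do not depend on $\mathbf t$ or on the functions. Evaluate the orbital integrals at $y'$ and $y$, and apply Proposition 4.2.1.1 on both sides. ∎

### 5.2. Proof of Theorem 1.2.5.1

**5.2.1.** By Proposition 2.2.1.1, the function $\mathbb 1$ matches the family $(\mathbb 1)$ on $Y_n$. The type $V_W$ is good exactly when $W$ is. Proposition 5.1.1.1 and Corollary 4.1.2.1 then show that $\Omega(\mathbf t,y')O(\mathbf t,y';\mathbb 1)$ equals $O(\mathbf t,y;\mathbb 1)$ for good $W$, and equals $0$ otherwise.

In the unramified situation $\mu=(-1)^{\mathrm{val}}$, and $\det h$ is a unit. So $\Omega$ is the sign in the statement. ∎

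### 5.3. Proof of Theorem 1.2.5.2

**5.3.1.** Let $f'\in\mathcal S(S_n)$. By Proposition 4.3.1.1, there is $\Psi'$ with $I(\cdot\,;\Psi')=O(\cdot\,;f')$. By Proposition 2.2.1.1, it matches a family $(\Psi_J)$. By Proposition 4.3.1.1 again, there are $f_W$ with
$$O(\cdot\,;f_W)=C_W\,I(\cdot\,;\Psi_{V_W}). \tag{6}$$
Proposition 5.1.1.1 shows that $(f_W)$ is a transfer of $f'$.

Conversely, let $(f_W)$ be given. The types $V_W$ are pairwise inequivalent. By Proposition 4.3.1.1, we can choose functions $\Psi_{V_W}$ satisfying (6). Put $\Psi_J=0$ for any remaining class $J$. Choose $\Psi'$ matching this family, and then $f'$ with $O(\cdot\,;f')=I(\cdot\,;\Psi')$. By Proposition 5.1.1.1, the function $f'$ is a transfer of $(f_W)$. ∎
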